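\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\mathrm{dist}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Speed of Biased Random Walks on Galton--Watson Trees]{Smoothness and Non-Analyticity of the Speed of Biased Random Walks on Galton--Watson Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60J80; Secondary: 60K37, 60J10}
\keywords{biased random walk, Galton--Watson tree, rate of escape, analytic}

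\begin{abstract}
We study the speed of the $\lambda$-biased random walk on a Galton--Watson tree with bounded offspring numbers and no leaves. Let $k$ be the minimal and $m$ the mean offspring number. We prove that the speed is infinitely differentiable on $(0,m)$ and real-analytic on $(0,k)$, and that for almost every offspring law it is real-analytic at no point of $[k,m)$. This answers a question of Lyons, Pemantle and Peres in the negative.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a Galton--Watson tree without leaves and with mean offspring number $m>1$. Consider the nearest neighbour random walk $(X_n)_{n\geq 0}$ on $T$ which gives weight $\lambda>0$ to the parent of the current vertex and weight $1$ to each child. For $\lambda<m$ the walk is transient (Lyons \cite{L}) and has a positive deterministic \textit{speed} $v=\lim_n |X_n|/n$ (Lyons, Pemantle and Peres \cite{LPP96}). In their list of open problems, Lyons, Pemantle and Peres \cite[Section 2]{LPP97} asked whether $v$ is a real-analytic function of $\lambda\in(0,m)$. We show that it is not. For almost every offspring law with a given finite support, we determine exactly where analyticity holds.

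Let us recall what is known. A\"id\'ekon \cite{A} expressed the speed through escape probabilities. Ben Arous, Hu, Olla and Zeitouni \cite{BHOZ} computed its slope at $\lambda=m$, and Ben Arous, Fribergh and Sidoravicius \cite{BFS} proved monotonicity for small $\lambda$. Bowditch and Tokushige \cite{BT} proved that the speed is differentiable in $\lambda$, which to our knowledge is the best regularity result so far. In homogeneous tree-like settings the answer to the analogous question is positive. Gilch \cite{Gi} proved analyticity of speed and entropy for random walks on regular languages, and Gou\"ezel \cite{Go} did so for hyperbolic groups.

Our starting point is the method of \cite{Gi}. There the walk is followed through a sequence of nested cones, it is cut at the last entry times into these cones, and its progress is measured in the Greenian distance (see also \cite{BHM}). Analyticity follows because the resulting generating functions converge beyond the point of interest. On a Galton--Watson tree this works directly when $\lambda$ is below the minimal offspring number. For larger $\lambda$ we use the Greenian distance to obtain an exponential moment for the number of \textit{visited vertices}, rather than for the number of steps. This gives analyticity in the \textit{offspring law}, together with smoothness in $\lambda$.

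We then use analyticity in one variable to disprove analyticity in the other. If the speed were analytic near $\lambda_0$ for many offspring laws, this property would propagate to the regular tree, as in the theorems of Bernstein and Siciak \cite{S} on separately analytic functions. All Taylor coefficients with respect to the offspring law would then be holomorphic in one disc around $\lambda_0$. These coefficients are sums over trees with finitely many irregular vertices, and the poles of the summands accumulate at $\lambda_0$. The main task is to show that the poles do not cancel. The mechanism is the one predicted by the theory of Yang and Lee \cite{YL} and by Griffiths' singularities \cite{Gr} in disordered magnets.

The paper is organized in the following way. Section \ref{sec:results} states the results, and Section \ref{sec:genfun} writes the speed in terms of a Green function. Section \ref{sec:cones} proves the regularity statements. In Section \ref{sec:defects} we study finite perturbations of the regular tree, and in Section \ref{sec:nonanalytic} we prove non-analyticity.

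\section{Biased Random Walks on Galton--Watson Trees}\label{sec:results}

\subsection{Definitions and Main Results}

Fix $d\geq 2$. A \textit{law} is a probability vector $p=(p_1,\dots,p_d)$. We write
$$
m=m(p)=\sum_i ip_i,\qquad k=k(p)=\min\{i\mid p_i>0\},
$$
and we assume $m>1$. In the Galton--Watson tree each vertex $x$ has $\nu_x$ children, where the $\nu_x$ are independent with law $p$. From a vertex $x$ other than the root, the \textit{$\lambda$-biased walk} moves to the parent with probability $\lambda/(\nu_x+\lambda)$ and to each child with probability $1/(\nu_x+\lambda)$. From the root it moves to a uniformly chosen child. Its speed is denoted by $v(p,\lambda)$.

The first two results are proved in Section \ref{sec:cones}.

\begin{Th}\label{th:smooth}
For every law $p$, the function $\lambda\mapsto v(p,\lambda)$ is real-analytic on $(0,k)$ and infinitely differentiable on $(0,m)$.
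\end{Th}

\begin{Th}\label{th:law}
For every $\lambda\geq 1$, the function $p\mapsto v(p,\lambda)$ is real-analytic on the set of laws with $m(p)>\lambda$.
\end{Th}

Every non-constant law with largest value $d$ has the form
\begin{equation}\label{equ:family}
p^\varepsilon=(1-\varepsilon)\delta_d+\varepsilon q,\qquad 0<\varepsilon<1,
\end{equation}
where $q$ is a probability measure on $\{1,\dots,d-1\}$. Recall that a set is \textit{polar} if it has logarithmic capacity zero. Polar sets have Hausdorff dimension zero. Our main result is proved in Section \ref{sec:nonanalytic}.

\begin{Th}\label{th:main}
Let $q$ be any probability measure on $\{1,\dots,d-1\}$ and let $k=\min\supp q$. For all $\varepsilon\in(0,1)$ outside a polar set, the function $\lambda\mapsto v(p^\varepsilon,\lambda)$ is real-analytic at no point of $[k,m(p^\varepsilon))$.
\end{Th}

\begin{Cor}\label{cor:ae}
Let $J$ be a finite set of at least two positive integers. For Lebesgue almost every law with support $J$, the speed is real-analytic at a point $\lambda\in(0,m)$ if and only if $\lambda<\min J$.
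\end{Cor}

\subsection{Examples}

On the $d$-ary tree the speed is $(d-\lambda)/(d+\lambda)$, so randomness is needed in Theorem \ref{th:main}. If $p_1=\varepsilon$ and $p_2=1-\varepsilon$, then for almost every $\varepsilon$ the speed is smooth but nowhere analytic on $[1,2-\varepsilon)$. In particular, it is not analytic at the simple random walk. Long unbranched paths are not the only cause: for $p_2=\varepsilon$ and $p_3=1-\varepsilon$ the same happens on $[2,3-\varepsilon)$.

\section{Generating Functions}\label{sec:genfun}

The \textit{cone} of a vertex $x$ consists of $x$ and its descendants. Let $\beta_x$ be the probability that the walk started at $x$ never leaves this cone. For a rooted tree we define $\beta$ in the same way, after attaching a parent to the root. Then
\begin{equation}\label{equ:beta}
1-\beta_x=\frac{\lambda}{\lambda+\sum_{y\text{ child of }x}\beta_y}.
\end{equation}
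Moreover, $\beta$ is the limit, as $h\to\infty$, of the solution of \eqref{equ:beta} with value $1$ at level $h$. Hence $\beta$ increases with the tree and decreases with $\lambda$. On the $d$-ary tree, $\beta=1-\lambda/d$ for $\lambda<d$. On a Galton--Watson tree, $\beta>0$ almost surely for $\lambda<m$ by \cite{L}.

We use the following formula of A\"id\'ekon \cite[Theorem 1.1]{A}. If $p_1<\lambda<m$, if $\nu$ has law $p$, and if $\beta_0,\beta_1,\dots$ are independent copies of $\beta$, independent of $\nu$, then
\begin{equation}\label{equ:aidekon}
v(p,\lambda)=\E\biggl[\frac{(\nu-\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\biggr]\Big/\,\E\biggl[\frac{(\nu+\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\biggr].
\end{equation}

Now let $T$ be an unrooted tree in which each vertex $x$ has degree $\nu_x+1\geq2$. For a closed path $\gamma=(x_0,\dots,x_n)$ and a vertex $o$ put
$$
w_\lambda(\gamma)=\lambda^{n/2}\prod_{i=0}^n\frac1{\nu_{x_i}+\lambda},\qquad G_T(o,o)=\sum_{\gamma:\,x_0=x_n=o}w_\lambda(\gamma).
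$$
This is the \textit{Green function} of the operator $\diag(\nu_x+\lambda)-\sqrt\lambda A$, where $A$ is the adjacency matrix. The same operator appears in the Ihara--Bass formula \cite{B}. Root $T$ at $o$. Half of the steps of a closed path are directed towards $o$, so the excursions into the cone of a neighbour $y$ of $o$ have total weight $(1-\beta_y)/(\nu_o+\lambda)$. Summing a geometric series gives
\begin{equation}\label{equ:G}
G_T(o,o)=\frac1{\lambda-1+\sum_{y\sim o}\beta_y}.
\end{equation}
The denominator is positive if $\lambda\geq1$ and some $\beta_y>0$. It is also positive if $\lambda<1$, since then $\beta_y\geq1-\lambda$.

Let $\U$ be the ordered tree in which the root $o$ has $d+1$ children and every other vertex has $d$ children. Given labels $\nu_x\in\{1,\dots,d\}$, let $o$ keep its first $\nu_o+1$ children and let every other vertex $x$ keep its first $\nu_x$ children. We write $\hat T$ for the component of $o$ when the labels are independent with law $p$. Since $\beta_0,\dots,\beta_\nu$ are exchangeable, \eqref{equ:aidekon} and \eqref{equ:G} yield
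\begin{equation}\label{equ:ND}
v=\frac ND,\qquad
\begin{aligned}
N&=\E\Bigl[\frac{\nu_o-\lambda}{\nu_o+1}\bigl(1+(1-\lambda)G_{\hat T}(o,o)\bigr)\Bigr],\\
D&=\E\Bigl[\frac{\nu_o+\lambda}{\nu_o+1}\bigl(1+(1-\lambda)G_{\hat T}(o,o)\bigr)\Bigr]>0.
\end{aligned}
\end{equation}
A \textit{loop} $\gamma$ is a closed path at $o$ in $\U$, together with labels on the visited vertices which keep all its edges. Let $n(\gamma)$ be its length, $r(\gamma)$ the number of visited vertices, and $p^\gamma$ the product of $p_{\nu_x}$ over these vertices. For every function $\varphi$ on $\{1,\dots,d\}$,
\begin{equation}\label{equ:loops}
\E\bigl[\varphi(\nu_o)G_{\hat T}(o,o)\bigr]=\sum_\gamma\varphi(\nu_o)\,p^\gamma\,w_\lambda(\gamma).
\end{equation}

\section{Cones and Last Entry Times}\label{sec:cones}

\subsection{Small Values of \texorpdfstring{$\lambda$}{lambda}}

Here the argument of \cite{Gi} carries over, with the regeneration times of \cite{LPP96} in the role of last entry times.

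\begin{Prop}\label{prop:small}
The speed is real-analytic on $(0,k)$.
\end{Prop}

\begin{proof}
Call $n\geq1$ a \textit{regeneration time} if the walk enters the cone of $X_n$ for the first time at time $n$ and never leaves it afterwards. Couple the walk with a random walk $(Y_n)$ on $\mathbb Z$ which steps up with probability $k/(k+\lambda)>1/2$, so that $|X_n|$ increases whenever $Y_n$ does. This coupling is taken from \cite{BFS}. If $Y_i<Y_n$ for all $i<n$ and $Y_i\geq Y_n$ for all $i>n$, then $n$ is a regeneration time. There are infinitely many such $n$, and the first one has an exponential moment.

The cone entered at a regeneration time is a Galton--Watson tree, and the walk in it is only conditioned never to leave. Hence the pieces between successive regeneration times are independent and identically distributed under the averaged law, and their length has an exponential moment. A possible piece $\sigma$ is a finite path with labels on all visited vertices except the last. Its probability is $P_\lambda(\sigma)\,\E[\beta]/\E[\beta]=P_\lambda(\sigma)$, where $P_\lambda(\sigma)$ is the product of the probabilities of its labels and of its steps. By the law of large numbers,
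$$
v=\sum_\sigma P_\lambda(\sigma)\,\mathrm{height}(\sigma)\Big/\sum_\sigma P_\lambda(\sigma)\,\mathrm{length}(\sigma),
$$
where the height is the level of the last vertex above the first. For complex $\lambda'$ near $\lambda$ we have $|P_{\lambda'}(\sigma)|\leq e^{C|\lambda'-\lambda|\,\mathrm{length}(\sigma)}P_\lambda(\sigma)$. Both series are therefore holomorphic near $\lambda$.
\end{proof}

\subsection{The Greenian Distance and the Range of Loops}

Throughout this subsection we fix a law $p^-$ and a number $\bar\lambda$ with $1\leq\bar\lambda<m(p^-)$. Constants are uniform over all $\lambda\in[1,\bar\lambda]$ and all laws $p$ which stochastically dominate $p^-$. The number of connected subsets of $\U$ of size $r$ containing $o$ is at most $B^r$, where $B=e(d+1)$.

Call a vertex $x\neq o$ of $\hat T$ \textit{$\delta$-good} if $\beta_x\geq\delta$. The counting in the next lemma follows the proof of anchored expansion by Chen and Peres \cite{CP}.

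\begin{Lemma}\label{lem:good}
There are $\delta,c,C>0$ such that, with probability at least $1-Ce^{-cr}$, every connected set $S\subset\hat T$ of size $r$ containing $o$ has at least $cr-1$ vertices which are $\delta$-good.
\end{Lemma}

\begin{proof}
The set $\partial S$ of outer neighbours of $S$ has $2+\sum_{x\in S}(\nu_x-1)$ elements.

Suppose first that at most $\alpha r$ vertices of $S$ have label at least $2$. Then all but at most $d\alpha r+3$ vertices of $S$ have exactly one child, and this child lies in $S$. The labelled set $S$ is determined by listing, in breadth-first order, the label of each vertex and the set of its children in $S$. So the probability that such a set exists is at most
$$
(p_1^-)^{(1-\alpha)r}\sum_{i\leq d\alpha r+3}\binom ri\bigl(d2^{d+1}\bigr)^i.
$$
Since $p_1^-<1$, we can fix $\alpha>0$ for which this decays exponentially.

All remaining sets satisfy $|\partial S|>\alpha r$. Given the labels on $S$, the cones of the vertices of $\partial S$ are independent Galton--Watson trees. Let $\pi$ be the probability that $\beta<\delta'$ for the parameters $p^-$ and $\bar\lambda$. By monotonicity, $\pi$ bounds the corresponding probability for $p$ and $\lambda$. Choose $\delta'>0$ so small that $B(4\pi)^{\alpha/2}\leq e^{-1}$. By a union bound, with probability at least $1-e^{-r}$ each remaining set has at least $\alpha r/2$ outer neighbours with $\beta\geq\delta'$. By \eqref{equ:beta}, their parents other than $o$ are $\delta$-good for $\delta=\delta'/(\bar\lambda+\delta')$. There are at least $\alpha r/(2d+2)-1$ such parents.
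\end{proof}

\begin{Prop}\label{prop:moment}
There are $\eta,C>0$ such that
$$
\sum_\gamma p^\gamma\,w_\lambda(\gamma)\,e^{\eta(r(\gamma)+n(\gamma)^{1/3})}\leq C.
$$
For $\lambda<1$ the same holds with $C\lambda^{-1/2}$ in place of $C$.
\end{Prop}

\begin{proof}
For $\lambda<1$ we have $\sqrt\lambda/(\nu+\lambda)\leq1/(\nu+1)$, so $w_\lambda\leq\lambda^{-1/2}w_1$. Hence we may assume $\lambda\geq1$. Let $W(n,r)$ be the sum of $p^\gamma w_\lambda(\gamma)$ over all loops of length $n$ which visit $r$ vertices. We bound it in two ways.

First, $w_\lambda(\gamma)$ is at most the probability that the $\lambda$-biased walk on $\hat T$, rooted at $o$, follows $\gamma$. Let $F(x)$ be the probability that this walk reaches $o$ from $x$, so that $-\log F(x)$ is the Greenian distance from $x$ to $o$. The walk has to leave the nested cones between $x$ and $o$ one after another. Hence $F(x)$ is the product of $1-\beta_y$ over the vertices $y\neq o$ on the geodesic from $o$ to $x$. The function $F$ is harmonic off $o$ and maximal at $o$, so $\sqrt F$ is superharmonic.

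Start the walk at a $\delta$-good vertex $x$ and put $Z=F(X_1)/F(x)$. Then $Z$ has mean $1$, and $Z\geq(1-\delta)^{-1}$ with probability at least $1/(d+1)$. Therefore
$$
\E_x\sqrt Z=1-\tfrac12\,\E_x\bigl(\sqrt Z-1\bigr)^2\leq\theta:=1-\frac{\delta^2}{8(d+1)}.
$$
Let $V_n$ be the number of visits to $\delta$-good vertices before time $n$. Then $\theta^{-V_n}\sqrt{F(X_n)}$ is a supermartingale. Thus, in every tree, the walk from $o$ satisfies $X_n=o$ and $V_n\geq j$ with probability at most $\theta^j$. Together with Lemma \ref{lem:good} this gives
\begin{equation}\label{equ:first}
W(n,r)\leq Ce^{-cr}+\theta^{cr-1}.
\end{equation}

Second, let $S\ni o$ be a connected subset of $\hat T$ of size $r$. Put $\Lambda=\diag(\nu_x+\lambda)$ and let $f$ be a real function supported on $S$. Orient the tree away from a vertex of $\partial S$. Then
$$
\langle f,(\Lambda-\sqrt\lambda A)f\rangle=\sum_{x\to y}\bigl(\sqrt\lambda f(y)-f(x)\bigr)^2.
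$$
Since $\lambda\geq1$, we have $|f(y)|\leq|f(x)|+|\sqrt\lambda f(y)-f(x)|$ on each oriented edge. By Cauchy--Schwarz, each $f(y)^2$ is at most $r$ times the sum above. So this sum is at least $\|f\|^2/r^2$. Consequently, the restriction of $\sqrt\lambda\,\Lambda^{-1/2}A\Lambda^{-1/2}$ to $S$ has norm at most $1-1/((d+\bar\lambda)r^2)$. Summing over $S$ gives
\begin{equation}\label{equ:second}
W(n,r)\leq B^r\exp\Bigl(-\frac n{(d+\bar\lambda)r^2}\Bigr).
\end{equation}

For a large constant $L$, use \eqref{equ:first} if $n\leq Lr^3$ and \eqref{equ:second} otherwise. We obtain $W(n,r)\leq C'e^{-2\eta(r+n^{1/3})}$ for some $\eta,C'>0$, and the claim follows.
\end{proof}

\subsection{Proofs of Theorems \ref{th:smooth} and \ref{th:law}}

\begin{Cor}\label{cor:holomorphic}
Let $\bar p$ be a law and let $I\subset(0,m(\bar p))$ be a compact interval. There is a neighbourhood $\mathcal O$ of $\bar p$ in $\C^d$ such that the series \eqref{equ:loops} and all its derivatives in $\lambda$ converge absolutely and uniformly on $\mathcal O\times I$.
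\end{Cor}

\begin{proof}
Let $\bar\lambda=\max(1,\max I)$ and $p^-=(1-t)\bar p+t\delta_1$, where $t>0$ is so small that $m(p^-)>\bar\lambda$. All laws near $\bar p$ dominate $p^-$. Take $\eta$ from Proposition \ref{prop:moment}. Among these laws choose $p'$ with $\bar p_i<e^\eta p_i'$ for all $i$, and set
$$
\mathcal O=\{p\in\C^d\mid |p_i|<e^\eta p_i'\text{ for all }i\}.
$$
On $\mathcal O$ we have $|p^\gamma|\leq e^{\eta r(\gamma)}(p')^\gamma$. On $I$ we have $|\partial_\lambda^jw_\lambda(\gamma)|\leq C_j(n(\gamma)+1)^jw_\lambda(\gamma)$. Now apply Proposition \ref{prop:moment} to $p'$.
\end{proof}

By \eqref{equ:ND}, the speed is therefore analytic in $p$ and smooth in $\lambda$ in the range $p_1<\lambda<m$. This proves Theorem \ref{th:law}. Since $p_1<1\leq k$, Theorem \ref{th:smooth} follows from Proposition \ref{prop:small}. \qed

\section{Trees with Finitely Many Defects}\label{sec:defects}

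From now on $q$ is fixed and $k=\min\supp q$. On the half-disc $\D=\{\lambda\in\C\mid|\lambda|<d,\ \operatorname{Re}\lambda>0\}$ we put
$$
u=\frac{\sqrt\lambda}d,\qquad b=1-\frac\lambda d,\qquad\kappa=d-\frac\lambda d,\qquad g=\frac b\kappa=\frac{d-\lambda}{d^2-\lambda}.
$$
None of these functions vanishes on $\D$, and $d|u|^2<1$ there.

\subsection{The Determinant}

A \textit{finite perturbation} is a tree $T$ with degrees $\nu_x+1$, where $\nu_x=d$ outside a finite set $\calC$ and $\nu_x\in\supp q$ on $\calC$. The elements of $\calC$ are the \textit{defects}. We put $a_x=d-\nu_x$ and
$$
K=\bigl(g\,a_y\,u^{\dist(x,y)}\bigr)_{x,y\in\calC},\qquad\zeta_T(\lambda,s)=\det(\Id-sK),\qquad\zeta_T(\lambda)=\zeta_T(\lambda,1).
$$
Closed paths in a tree have even length, so $\zeta_T$ is rational in $\lambda$. It is not identically zero, because $K=\diag(a_x/d)$ at $\lambda=0$.

The subtree spanned by $\calC$, with its labels $\nu_x$, is the \textit{hull} $H$ of $T$. It determines $T$, and we also write $\zeta_H$ and $G_H$. Any subset of $\calC$, with the same labels and distances, is again the set of defects of a finite perturbation: attach $d$-ary cones to the other defects.

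\begin{Lemma}\label{lem:resolvent}
For $\lambda\in(0,d)$ we have $\zeta_T(\lambda)\neq0$, and for every vertex $o$,
\begin{equation}\label{equ:BS}
\kappa\,G_T(o,o)=1+g\sum_{x,y\in\calC}u^{\dist(o,x)}\,a_x\,(\Id-K)^{-1}_{xy}\,u^{\dist(y,o)}.
\end{equation}
For $x\in\calC$ we have $b\,a_xG_T(x,x)=(\Id-K)^{-1}_{xx}-1$. In particular,
\begin{equation}\label{equ:trace}
b\sum_{x\in\calC}a_xG_T(x,x)=-\partial_s\log\zeta_T(\lambda,s)\big|_{s=1}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $S$ be a finite subtree containing $\calC$ and $o$. At $x\in S$ there hang $h_x=\nu_x+1-\deg_Sx$ cones, all of them $d$-ary. Sum over the excursions into these cones. The remaining Neumann series converges by \eqref{equ:G}. Hence
$$
M=\diag\bigl(\nu_x+\lambda-(1-b)h_x\bigr)-\sqrt\lambda A_S
$$
is invertible, and $G_T(o,o)=M^{-1}_{oo}$. The same matrix for the regular tree containing $S$ is $M_0=M+b\diag(a_x)$. A direct check gives $(M_0^{-1})_{xy}=u^{\dist(x,y)}/\kappa$. Thus $\det M=\zeta_T\det M_0$. The formulas follow from the identity $M^{-1}=M_0^{-1}+M_0^{-1}\,b\diag(a_x)\,M^{-1}$.
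\end{proof}

We use \eqref{equ:BS} to extend $G_T(o,o)$ to a rational function of $\lambda$. Its poles in $\D$ are zeros of $\zeta_T$.

\subsection{Zeros of the Determinant}

Let $E_n$ be the countable set of zeros in $\D$ of all $\zeta_T$ with at most $n$ defects. A point of $E_n\setminus E_{n-1}$ is said to have \textit{order} $n$. We have $E_1=\emptyset$, because $ga=1$ means $\lambda(a-1)=d(a-d)<0$.

Consider a sequence of finite perturbations with $n$ defects each. Along a subsequence, the labels of the defects are constant and each of their mutual distances is constant or tends to infinity. The defects then split into \textit{clusters}, and $K$ converges to a block diagonal matrix. Therefore
\begin{equation}\label{equ:clusters}
\zeta_T\longrightarrow\prod_{\text{clusters}}\zeta_{\text{cluster}}\qquad\text{locally uniformly on }\D.
\end{equation}
If there is only one cluster, we may assume that the hull is constant. This gives the following lemma.

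\begin{Lemma}\label{lem:isolated}
The set $E_n$ is closed in $\D$. A point of order $n$ is isolated in $E_n$, and it is a zero of $\zeta_H$ for only finitely many hulls $H$ with $n$ defects. \qed
\end{Lemma}

\begin{Lemma}\label{lem:accumulate}
Every neighbourhood of a point $\lambda_0\in(k,d)$ meets $\bigcup_nE_n$.
\end{Lemma}

\begin{proof}
Suppose that a disc $U\subset\D$ around $\lambda_0$ contains no such point. For a rooted tree $t$ with finitely many defects, $\alpha_t=1-\beta(t)$ is rational in $\lambda$ by \eqref{equ:beta}. Joining the roots $x,x'$ of two such trees $t,t'$ by an edge gives a finite perturbation $T$. By \eqref{equ:beta} and \eqref{equ:G},
$$
1/G_T(x,x)=\lambda/\alpha_t-\alpha_{t'}.
$$
This function has no zero in $U$.

Take three trees $t'$ for which the values $\alpha_{t'}(\lambda_0)$ are distinct. For instance, take the $d$-ary tree, the tree whose only defect is a root with $k$ children, and the tree with one more defect at a child of that root. After shrinking $U$, the meromorphic functions $\lambda/\alpha_t$ omit three holomorphic functions with disjoint graphs. By Montel's theorem, applied to the cross-ratios, they form a normal family.

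Choose $\nu_1,\nu_2,\ldots\in\{k,d\}$ with $(\nu_1\cdots\nu_h)^{1/h}\to\lambda_0$. Let $t_h$ be the tree in which the vertices of level $i-1$ have $\nu_i$ children for $i\leq h$, and all later vertices have $d$ children. By \eqref{equ:beta},
$$
\frac1{\beta(t_h)}=\sum_{i=0}^{h-1}\frac{\lambda^i}{\nu_1\cdots\nu_i}+\frac{\lambda^h}{\nu_1\cdots\nu_h\,b}.
$$
So $\lambda/\alpha_{t_h}$ tends to $\lambda$ for real $\lambda>\lambda_0$, and to a limit different from $\lambda$ for real $\lambda<\lambda_0$. No meromorphic function on $U$ has these values, which contradicts normality.
\end{proof}

\subsection{Expansion around the Regular Tree}

For a function $\varphi$ on the labels let
$$
\Phi(\varepsilon,\lambda)=\E\bigl[\varphi(\nu_o)G_{\hat T}(o,o)\bigr],
$$
where the labels have the law $p^\varepsilon$ of \eqref{equ:family}. For real $\lambda\in(0,d)$ this function is holomorphic near $\varepsilon=0$, by Corollary \ref{cor:holomorphic}. Let $\Phi_n(\lambda)$ be its $n$-th Taylor coefficient.

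For a finite set $\calC\subset\U$ and labels $c:\calC\to\supp q$, put $q^c=\prod_{x\in\calC}q_{c(x)}$. For $\calC'\subset\calC$, let $T(c,\calC')$ be the tree defined by the labels $c$ on $\calC'$ and the label $d$ elsewhere. Some elements of $\calC'$ may be cut off from the root in this tree. Define
$$
\Delta(c)=\sum_{\calC'\subset\calC}(-1)^{|\calC\setminus\calC'|}\,\varphi(\nu_o)\,G_{T(c,\calC')}(o,o),
$$
where $\nu_o$ is the label of $o$ in $T(c,\calC')$. Expanding the product of the measures $\delta_d+\varepsilon(q-\delta_d)$ in each term of \eqref{equ:loops} gives
\begin{equation}\label{equ:expansion}
\Phi_n(\lambda)=\sum_{|\calC|=n}\ \sum_cq^c\,\Delta(c).
\end{equation}
The rearrangement is allowed by absolute convergence of \eqref{equ:loops} at the vector $(1+|\varepsilon|)\delta_d+|\varepsilon|q$, for small $|\varepsilon|$.

\begin{Lemma}\label{lem:continuation}
The series \eqref{equ:expansion} converges absolutely and locally uniformly on $\D\setminus E_n$.
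\end{Lemma}

\begin{proof}
In the subtree of $\U$ spanned by $\calC\cup\{o\}$, mark the elements of $\calC\cup\{o\}$ and the branching points. The marked vertices are joined by paths $e$ of lengths $\ell_e\geq1$. The \textit{type} of $(\calC,c)$ records the tree of marked vertices, which of them lie in $\calC$, their labels, and the index of the child through which each path leaves its upper end. There are finitely many types. Given the type and the lengths, there are at most $\prod_ed^{\ell_e}$ sets $\calC$.

Fix a type. It determines which elements of each $\calC'$ are cut off. In \eqref{equ:BS}, replace each $u^{\dist(x,y)}$ by the product of variables $z_e$ over the paths between $x$ and $y$. This turns $\Delta(c)$ into a rational function $\Delta(\lambda,z)$ which depends only on the type, and $\Delta(c)$ is its value at $z_e=u^{\ell_e}$. It has two properties.
\begin{enumerate}
\item It is even in each $z_e$. Indeed, changing the sign of $z_e$ conjugates $K$ by a diagonal matrix of signs, and these signs cancel in \eqref{equ:BS}.
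\item It vanishes if some $z_e=0$. Indeed, the defects beyond $e$ then do not affect \eqref{equ:BS}. Since $\calC$ has an element beyond $e$, the terms of $\Delta$ cancel in pairs.
\end{enumerate}

Let $Q\subset\D\setminus E_n$ be compact. The set of all $(\lambda,(u^{\ell_e})_e)$ with $\lambda\in Q$ and $1\leq\ell_e\leq\infty$ is compact, where $u^\infty=0$. At each of its points, every determinant $\det(\Id-K)$ that occurs is a product of functions $\zeta_T(\lambda)$ with at most $n$ defects, and is therefore non-zero. So $\Delta$ is holomorphic near the point, and it is divisible by $z_e^2$ for each coordinate that vanishes there. By compactness,
$$
|\Delta(c)|\leq C\prod_e|u|^{2\ell_e}\qquad\text{on }Q.
$$
The claim follows because $d|u|^2<1$.
\end{proof}

\section{Non-Analyticity of the Speed}\label{sec:nonanalytic}

Write $v(\varepsilon,\lambda)=v(p^\varepsilon,\lambda)$. For real $\lambda\in(1,d)$, let $v_n(\lambda)$, $N_n(\lambda)$ and $D_n(\lambda)$ be the Taylor coefficients at $\varepsilon=0$ of the functions in \eqref{equ:ND}. Thus $v_0=(d-\lambda)/(d+\lambda)$. By Lemma \ref{lem:continuation}, $N_n$ and $D_n$ extend holomorphically to $\D\setminus E_n$. The crucial point is the following proposition.

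\begin{Prop}\label{prop:singular}
Let $\lambda_0\in(k,d)$. There is no disc around $\lambda_0$ to which all the functions $v_n$ extend holomorphically.
\end{Prop}

In the next two subsections we assume that $U$ is such a disc and derive a contradiction. We may suppose that $U\subset\D$ and $1\notin U$.

\subsection{An Identity for Residues}

For a hull $H$ with set of defects $\calC$, let $\Aut H$ be its group of label-preserving automorphisms and put
$$
\omega(H)=\frac1{|\Aut H|}\prod_{x\in\calC}q_{\nu_x}\prod_{x\in H}\frac{\nu_x!}{(\nu_x+1-\deg_Hx)!}>0.
$$

\begin{Lemma}\label{lem:residue}
If $\lambda_*\in U$ has order $n$, then
\begin{equation}\label{equ:residue}
\sum_H\omega(H)\,\Res_{\lambda=\lambda_*}\partial_s\log\zeta_H(\lambda,s)\big|_{s=1}=0.
\end{equation}
The sum is over the isomorphism classes of hulls with $n$ defects and $\zeta_H(\lambda_*)=0$.
\end{Lemma}

\begin{proof}
The identity
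$$
N_n-v_0D_n=\sum_{i=1}^nv_iD_{n-i}
$$
holds for real $\lambda\in U$. It extends to $U\setminus E_n$, which is connected because $E_n$ is closed and countable. The right-hand side is holomorphic at $\lambda_*$, since $\lambda_*\notin E_{n-1}$. Now
$$
(\nu-\lambda)-v_0(\nu+\lambda)=-\frac{2\lambda(d-\nu)}{d+\lambda}.
$$
Hence, up to a function holomorphic on $U$, the left-hand side equals $\frac{2\lambda(\lambda-1)}{d+\lambda}\Phi_n$ for the choice $\varphi(\nu)=(d-\nu)/(\nu+1)$. So the residue of $b\,\Phi_n$ at $\lambda_*$ is zero.

By Lemmas \ref{lem:isolated} and \ref{lem:continuation}, we may compute this residue term by term in \eqref{equ:expansion}. A term can be singular at $\lambda_*$ only if its tree has $n$ defects. Then $\calC'=\calC$ and no element of $\calC$ is cut off. Also $o\in\calC$, since $\varphi(d)=0$.

Given a hull $H$ and a defect $x\in H$, the number of embeddings of $H$ into $\U$ which send $x$ to $o$ and use only kept edges is
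$$
(\nu_x+1)\prod_{y\in H}\frac{\nu_y!}{(\nu_y+1-\deg_Hy)!}.
$$
Each $(\calC,c)$ with hull $H$ arises from exactly $|\Aut H|$ pairs of a defect and an embedding. The residue of $b\,\Phi_n$ is therefore the residue of $\sum_H\omega(H)\,b\sum_xa_xG_H(x,x)$. Now apply \eqref{equ:trace}.
\end{proof}

\subsection{Adding a Distant Defect}

The residues in \eqref{equ:residue} are complex numbers and might cancel at a given point. We will produce infinitely many points at which \eqref{equ:residue} involves one and the same rational function. This function must then vanish identically, but it is positive for small $\lambda>0$.

\begin{proof}[Proof of Proposition \ref{prop:singular}]
By Lemma \ref{lem:accumulate}, there is a point $\lambda_*\in U$ of some order $n\geq2$. Call a hull $H$ with $n$ defects and $\zeta_H(\lambda_*)=0$ a \textit{core}. Consider triples $\tau=(H,x,a)$, where $H$ is a core, $x\in H$ satisfies $\deg_Hx\leq\nu_x$, and $d-a\in\supp q$. Up to isomorphism there are finitely many triples, by Lemma \ref{lem:isolated}.

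Let $H_\tau^j$ be the hull obtained by attaching at $x$ a path of length $j$ which ends in a new defect with label $d-a$. For large $j$ the new defect is the only one that is far from all others. So these hulls are pairwise non-isomorphic, and their automorphisms are those of $H$ that fix $x$. Each inner vertex of the path contributes a factor $d$ to $\omega$. Hence there are constants $\omega_\tau>0$ with
\begin{equation}\label{equ:weights}
\omega(H_\tau^j)=\omega_\tau d^j\qquad\text{for large }j.
\end{equation}

\textit{Step 1: the determinant of $H_\tau^j$.} Let $\calC$ and $K$ belong to $H$. Taking the Schur complement with respect to $\calC$ gives
\begin{equation}\label{equ:schur}
\zeta_{H_\tau^j}(\lambda,s)=\zeta_H(\lambda,s)\,(1-sga)\,\bigl(1-u^{2j}f_\tau(\lambda,s)\bigr),
\end{equation}
where
$$
f_\tau(\lambda,s)=\frac{s^2g^2a}{1-sga}\sum_{y,y'\in\calC}u^{\dist(x,y)}\,a_y\,(\Id-sK)^{-1}_{yy'}\,u^{\dist(y',x)}.
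$$
This is a rational function of $\lambda$ and $s$. We write $f_\tau(\lambda)=f_\tau(\lambda,1)$ and
$$
R_\tau(\lambda)=\frac{\partial_sf_\tau(\lambda,1)}{f_\tau(\lambda,1)}.
$$
For small $\lambda>0$ we have $ga<1$, and $K$ has positive entries and spectral radius less than $1$. Then $f_\tau$ is a non-constant power series in $s$ with non-negative coefficients and radius of convergence greater than $1$. Therefore
\begin{equation}\label{equ:positive}
R_\tau(\lambda)>0\qquad\text{for small }\lambda>0.
\end{equation}

At least one $f_\tau$ has a pole at $\lambda_*$. To see this, let $x$ be a leaf of a core $H$. It is a defect, and $\deg_Hx=1\leq\nu_x$. By Cramer's rule, $(\Id-K)^{-1}_{xx}=\zeta_{H'}/\zeta_H$, where $H'$ is the hull of the other $n-1$ defects. Since $\lambda_*$ has order $n$, we have $\zeta_{H'}(\lambda_*)\neq0$. By Lemma \ref{lem:resolvent}, $G_H(x,x)$ has a pole at $\lambda_*$. So does
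$$
f_\tau=\frac{ga}{1-ga}\bigl(\kappa\,G_H(x,x)-1\bigr).
$$

\textit{Step 2: the zeros near $\lambda_*$.} Suppose that hulls with at most $n+1$ defects have zeros which tend to $\lambda_*$ and differ from it. Along a subsequence, \eqref{equ:clusters} shows that there is more than one cluster and that one cluster is a core. What remains is a single defect which moves to infinity. Hence, for every $j_0$, there is a punctured neighbourhood of $\lambda_*$ in which all zeros of hulls with at most $n+1$ defects come from the hulls $H_\tau^j$ with $j\geq j_0$. By \eqref{equ:schur}, these zeros are the solutions of
\begin{equation}\label{equ:zero}
u^{2j}f_\tau(\lambda)=1,
\end{equation}
and they have order $n+1$.

If $f_\tau$ is holomorphic at $\lambda_*$, then \eqref{equ:zero} has no solution near $\lambda_*$ for large $j$. If $f_\tau$ has a pole of order $\mu$, then Rouch\'e's theorem provides solutions for all large $j$. They differ from $\lambda_*$, and every solution near $\lambda_*$ satisfies $|\lambda-\lambda_*|^\mu\leq Cd^{-j}$. The logarithmic derivative of the left-hand side of \eqref{equ:zero} is $j/\lambda+f_\tau'/f_\tau$. At a solution its second term is exponentially large in $j$, so it does not vanish. Thus all these zeros are simple.

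We now replace $\lambda_*$ by one of these zeros in $U$, and $n$ by $n+1$. After this replacement, every core has a \textit{simple} zero at $\lambda_*$. Everything said so far applies to the new point, and in addition each $f_\tau$ has at most a simple pole there.

\textit{Step 3: no cancellation.} Fix a triple $\tau_0$ for which $f_0=f_{\tau_0}$ has a pole at $\lambda_*$. For large $j$ let $\lambda_j\in U$ be a solution of $u^{2j}f_0=1$, with $\lambda_j\to\lambda_*$. Since $\lambda_j\neq\lambda_*$, every subsequence takes infinitely many values.

By Step 2, for large $j$ each hull with $n+1$ defects whose determinant vanishes at $\lambda_j$ is some $H_\tau^{j+h}$, where $f_\tau$ has a simple pole at $\lambda_*$. Then
$$
u(\lambda_j)^{2h}=f_0(\lambda_j)/f_\tau(\lambda_j).
$$
The right-hand side stays bounded away from $0$ and $\infty$, so $h$ is bounded. Pass to a subsequence along which the set $\mathcal S$ of these pairs $(\tau,h)$ is constant. It contains $(\tau_0,0)$.

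For $(\tau,h)\in\mathcal S$, the rational functions $u^{2h}f_\tau$ and $f_0$ agree at infinitely many points, so they are equal. By \eqref{equ:schur},
$$
\Res_{\lambda=\lambda_j}\partial_s\log\zeta_{H_\tau^{j+h}}(\lambda,s)\big|_{s=1}=\frac{R_\tau(\lambda_j)}{j/\lambda_j+f_0'(\lambda_j)/f_0(\lambda_j)}.
$$
The denominator is the same for all pairs in $\mathcal S$. Lemma \ref{lem:residue}, applied at $\lambda_j$, and \eqref{equ:weights} now give
$$
\sum_{(\tau,h)\in\mathcal S}\omega_\tau\,d^h\,R_\tau(\lambda_j)=0.
$$
So the rational function $\sum_{\mathcal S}\omega_\tau d^hR_\tau$ has infinitely many zeros and vanishes identically. This contradicts \eqref{equ:positive}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

We use two classical facts.
\begin{enumerate}
\item A smooth function on a compact interval $I$ is analytic on $I$ if and only if its Chebyshev coefficients decay geometrically. If they are bounded by $C\theta^j$ with $\theta<1$, the Chebyshev series converges uniformly on a complex neighbourhood of $I$ which depends only on $I$ and $\theta$.
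\item Let $\Omega\subset\C$ be a bounded domain and let $X\subset\Omega$ be compact and not polar, with $\Omega\setminus X$ connected. For each compact $Q\subset\Omega\setminus X$ there is $c>0$ such that $\sup_Q|f|\leq(\sup_X|f|)^c$ for all holomorphic $f$ on $\Omega$ with $|f|\leq1$. This is the two-constants theorem; see \cite[Section 4.3]{R}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take rational numbers $0<\varepsilon_0<\varepsilon_1<1$, $M>0$ and $\theta\in(0,1)$. Take also a compact interval $I\subset(k,m(p^{\varepsilon_1}))$ with distinct rational endpoints. Let $c_j(\varepsilon)$ be the Chebyshev coefficients of $v(\varepsilon,\cdot)$ on $I$, and put
$$
X=\bigl\{\varepsilon\in[\varepsilon_0,\varepsilon_1]\bigm||c_j(\varepsilon)|\leq M\theta^j\text{ for all }j\bigr\}.
$$
Analyticity is an open condition in $\lambda$. So if $v(\varepsilon,\cdot)$ is analytic at some point of $[k,m(p^\varepsilon))$, then $\varepsilon$ lies in one of these countably many sets $X$. It suffices to show that each $X$ is polar.

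The mean $m(p^\varepsilon)$ decreases in $\varepsilon$, so Corollary \ref{cor:holomorphic} applies along the whole segment $[0,\varepsilon_1]$. Hence there is a bounded connected complex neighbourhood $\Omega$ of this segment such that $N$ and $D$ are continuous and bounded on $\Omega\times I$ and holomorphic in $\varepsilon$. Since $D>0$ on $[0,\varepsilon_1]\times I$, we can shrink $\Omega$ so that $|D|$ is bounded below. Thus the functions $c_j$ are holomorphic on $\Omega$ and bounded uniformly in $j$. In particular, $X$ is compact.

Suppose that $X$ is not polar. By the two-constants theorem there are $C,c,\rho>0$ with
$$
|c_j(\varepsilon)|\leq C\theta^{cj}\qquad\text{for }|\varepsilon|\leq\rho\text{ and all }j.
$$
The Chebyshev series then defines a holomorphic function on $\{|\varepsilon|<\rho\}\times U$, where $U$ is a complex neighbourhood of $I$. It agrees with $v$ for $0\leq\varepsilon<\rho$ and $\lambda\in I$. So all $v_n$ extend holomorphically to $U$, which contradicts Proposition \ref{prop:singular}.
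\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ae}]
Take $d=\max J$. The description by Chebyshev coefficients shows that the exceptional laws form a Borel set. By Theorem \ref{th:main}, this set meets every segment \eqref{equ:family} in a null set. Now apply Fubini's theorem and Theorem \ref{th:smooth}.
\end{proof}

\appendix
\section{Remarks on the Assumptions}

We expect that the exceptional set in Theorem \ref{th:main} is empty. Our argument does not show this, and it does not decide the question for any prescribed value of $\varepsilon$. Bounded offspring numbers were used in the counting of Section \ref{sec:cones} and in the expansion around the $d$-ary tree. We make no claim about unbounded laws or trees with leaves. The question from \cite{LPP97} whether the speed is monotone in $\lambda$ is not addressed here.

\end{document}
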